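\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem{qst}[thm]{Question}

\DeclareMathOperator{\maxd}{maxd}
\DeclareMathOperator{\mind}{mind}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\wri}{wr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\so}{{\bullet}}
\newcommand{\gh}{{\circ}}

\begin{document}

\title{Crossing number of a satellite of an alternating knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The satellite crossing number conjecture, in its winding number form, says that
a satellite of a knot $K$ with winding number $w$ has at least $w^2c(K)$
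crossings. We prove it, with no restriction on the pattern, when $K$ is an
alternating knot, an adequate knot, a torus knot, or any connected sum of such
knots. The bound is sharp. In particular the crossing number is additive on
these connected sums. We also prove the inequality for proper alternating
virtual knots. The main step is a skein identity which removes all cancellation
from the formula for the colored Jones polynomial of a satellite.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface, $K$ an oriented knot in
$\Sigma\times I$, and $V$ a tubular neighborhood of $K$. Classical knots are the
case $\Sigma=S^2$. By a \emph{satellite} of $K$ we mean any oriented link $L$ in
the interior of $V$. The pair $(V,L)$ is the \emph{pattern}, and the absolute
value of the class of $L$ in $H_1(V)\cong\mathbf Z$ is the \emph{winding
number}. For a diagram $D$ on $\Sigma$, let $c(D)$, $c_+(D)$ and $c_-(D)$ be the
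numbers of all, of positive and of negative crossings. The \emph{crossing
number} $c(L)$ of a link is the minimum of $c(D)$ over its diagrams.

The span of the Jones polynomial determines the crossing number of an
alternating knot. The conclusion extends to adequate diagrams, which are defined
in Section~\ref{sec:def}.

\begin{thm}[Kauffman \cite{Kau}, Murasugi \cite{Mu}, Thistlethwaite
\cite{Th1,Th2}]\label{thm:KMT}
If a classical knot $K$ has a reduced alternating diagram $D$, or more generally
an adequate diagram $D$, then $c(K)=c(D)$.
\end{thm}

Kamada \cite{Kam} computed the span for proper alternating virtual link diagrams
and asked whether they are minimal too. This was confirmed in \cite{BK,BKS}.

A much stronger kind of minimality is expected. The obvious diagram of a
satellite with winding number $w$ has at least $w^2$ crossings for each crossing
of $K$, and it is conjectured that
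\begin{equation}\label{eq:conj}
c(L)\ge w^2c(K).
\end{equation}
The conjecture goes back to the work of Freedman and He on the energy of knotted
magnetic fields \cite{FH,He}; see \cite{BM} for its statement. For $w\ne0$ it
implies the inequality $c(L)\ge c(K)$ of \cite[Problem~1.67]{Ki}. To our
knowledge, there was no non-trivial knot $K$ for which \eqref{eq:conj} was known
for all satellites.

\begin{thm}\label{thm:main}
Let $K$ be a knot in $\Sigma\times I$ with an adequate diagram $D$, and let $L$
be a satellite of $K$ with winding number $w$. Then every diagram $E$ of $L$ on
$\Sigma$ satisfies
$$c_+(E)\ge w^2c_+(D),\qquad c_-(E)\ge w^2c_-(D).$$
In particular, $c(L)\ge w^2c(K)$ for every satellite of a classical alternating
knot.
\end{thm}

Theorem~\ref{thm:KMT} is the case $L=K$, $\Sigma=S^2$. Equality holds for the
$w$-parallel of $D$.

We call a diagram a \emph{fully twisted closed braid} if it, or its mirror image,
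is the closure of $(\sigma_1\cdots\sigma_{b-1})^b\beta$ for a positive braid word
$\beta$ on $b$ strands. Every torus knot has such a diagram.

\begin{thm}\label{thm:sum}
Let $K$ be a classical knot with a diagram $D=D_0\#D_1\#\cdots\#D_r$, where $D_0$
is adequate (possibly without crossings) and $D_1,\dots,D_r$ are fully twisted
closed braids. Then the inequalities of Theorem~\ref{thm:main} hold for every
diagram $E$ of every satellite of $K$. In particular,
$c(K)=c(D_0)+\dots+c(D_r)$.
\end{thm}

Let $c_w(K)$ be the least crossing number of a knot which is a satellite of $K$
with winding number $w\ge1$.

\begin{cor}\label{cor:asym}
Let $K$ be a connected sum of classical adequate knots and torus knots. Then
$$w^2c(K)\le c_w(K)\le w^2c(K)+w-1.$$
Hence $c_w(K)/w^2$ has infimum and limit equal to $c(K)$.
\end{cor}

\begin{proof}
A connected sum of adequate diagrams is adequate, so Theorem~\ref{thm:sum} gives
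the lower bound. For the upper bound, insert $\sigma_1\cdots\sigma_{w-1}$ in the
$w$-parallel of a minimal diagram.
\end{proof}

For adequate companions, sharp or nearly sharp bounds were known for particular
patterns: cables (Stoimenow \cite{St}, Kalfagianni and McConkey \cite{KM}), and
certain Whitehead and Mazur doubles \cite{KL,BMT}. Baker and Motegi \cite{BM}
treated highly twisted satellites. A preprint of Jim\'enez Pascual \cite{JP}
states a bound with main term $\frac12M^2c(K)$ for adequate $K$, where $M$ is the
degree of the bracket of the pattern in the solid torus. For arbitrary
companions, Freedman and He \cite{FH} bounded $c(L)$ below by $w^2$ times the
genus of $K$. Lackenby \cite{La} proved $c(L)\ge10^{-13}c(K)$, and Ketchell
\cite{Ke} proved $c(L)\ge\frac25(\eta^2c(K))^{1/11}$, for satellite knots of
wrapping number $\eta\ge1$. Those two bounds also apply when $w=0$, where ours
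say nothing. Additivity of the crossing number was known for sums of adequate
knots, and for a class containing the torus knots and some alternating knots
\cite{Di,Gr}. (A proof of additivity in general is claimed in the preprint
\cite{Kaw}, which we do not use.)

The obstacle to proving Theorem~\ref{thm:main} by a span computation is
cancellation. The $n$-colored bracket of $L$ is a sum of colored brackets of $K$,
and for an arbitrary pattern one has no control of the coefficients. We therefore
allow a bounded number of single strands to be attached to the $n$-parallel of
$L$. However they lie in the complement of $L$, they add only $O(n)$ crossings to
the $c(E)n^2$ crossings of the parallel of $E$. In Section~\ref{sec:ghost} we
show that a finite linear combination of such objects is, up to a power of the
variable, \emph{exactly} the knot $K$ colored by $wn$. The two theorems are
deduced in Sections~\ref{sec:proof} and~\ref{sec:braid}. Virtual knots are
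treated in Section~\ref{sec:rem}.

\section{Definitions}\label{sec:def}

We work over $R=\mathbf Q(A)$ and put
$$q=A^2,\qquad h=q-q^{-1},\qquad [N]=(q^N-q^{-N})/h,\qquad \delta=-q-q^{-1}.$$
The maximal and minimal degrees in $A$ are written $\maxd$ and $\mind$. They
extend additively to quotients of polynomials, and $\maxd0=-\infty$,
$\mind0=\infty$. A sequence $r_n\in R$, defined for large $n$, is \emph{tame} if
$\maxd r_n\le Cn$ and $\mind r_n\ge-Cn$ for some constant $C$. Sums and products
of tame sequences are tame. The writhe of $D$ is $\wri D=c_+(D)-c_-(D)$.

\subsection*{The bracket}
For a diagram $D$ on $\Sigma$ let
$$\br D=\sum_SA^{\natural S}\delta^{\sharp S}.$$
Here $S$ runs over the states, $\natural S$ is the number of A-splices minus the
number of B-splices, and $\sharp S$ counts all loops of $S$, contractible or not.
This is an invariant of framed links in $\Sigma\times I$. Let $S_A$ and $S_B$ be
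the all-A and all-B states. Changing one splice changes $\sharp S$ by at most
one, so
\begin{equation}\label{eq:span}
\maxd\br D\le c(D)+2\sharp S_A,\qquad \mind\br D\ge-c(D)-2\sharp S_B.
\end{equation}
The diagram is \emph{adequate} if, at each crossing, the two arcs of $S_A$ lie on
different loops and so do the two arcs of $S_B$. In that case no other state
reaches the bounds \eqref{eq:span}, and they are equalities. Reduced alternating
diagrams on $S^2$ are adequate, and so are the proper alternating diagrams of
\cite{Kam}; see \cite[Lemma~3.2 and Section~4]{Kam}.

Let $\varphi_m\in\mathbf Z[z]$ be the monic polynomial with
$\varphi_m(x+x^{-1})=x^m+x^{m-2}+\dots+x^{-m}$. The \emph{colored bracket}
$\br{D;m}$ is obtained from $\varphi_m(z)$ by replacing $z^k$ with $\br{D^k}$,
where $D^k$ is the blackboard $k$-parallel. The next lemma is standard; compare
\cite[Chapter~5]{Li}.

\begin{lem}\label{lem:adeq}
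If $D$ is adequate, then $\maxd\br{D;m}=c(D)m^2+2m\,\sharp S_A$ and
$\mind\br{D;m}=-c(D)m^2-2m\,\sharp S_B$.
\end{lem}

\begin{proof}
The all-A state of $D^m$ is the $m$-parallel of $S_A$. Each crossing of $D^m$
joins two different copies of one loop, or copies of two different loops. The
same is true for $S_B$. Hence $D^m$ is adequate and $\br{D^m}$ has the stated
degrees. They are strictly monotone in $m$, so the lower terms of $\varphi_m$ do
not affect them.
\end{proof}

\subsection*{The skein algebra of the annulus}
Let $\Omega=[0,1]\times\mathbf R/\mathbf Z$ be the flat annulus, with the second
coordinate drawn upward. For an oriented diagram $Q$ in $\Omega$, let $\wind Q$
be its homology class. Let $\rot Q$ be the total number of counterclockwise turns
of its tangent, so that closed braids have $\rot=0$. The bracket
$\br Q_\Omega\in R[z]$ is defined as above, except that an essential loop counts
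$z$ instead of $\delta$.

For $N\ge1$, let $\mathcal C_N$ be the $R$-span of oriented diagrams in $\Omega$
modulo the second and third Reidemeister moves and the following relations:
$X_+-X_-=hX_0$ for the usual skein triple, a positive curl is a factor $q^N$, and
a trivial circle is a factor $[N]$. It follows that a negative curl is a factor
$q^{-N}$. Placing annuli side by side makes $\mathcal C_N$ an algebra. For
$m\ge1$ let $B_m$ be the closure of the upward braid
$\sigma_1\cdots\sigma_{m-1}$, and let $B_{-m}$ be its rotation by $\pi$. By a
theorem of Turaev \cite{Tu1}, \emph{the elements $B_{\pm m}$ generate the algebra
$\mathcal C_N$.}

Braids on $m$ strands modulo the skein relation form the Hecke algebra $H_m$,
whose generators satisfy $g_i^2=1+hg_i$. For a permutation $\pi$ of length
$\ell(\pi)$, let $g_\pi$ be its positive permutation braid. The
\emph{symmetrizer}
$$p_m=\sum_\pi q^{\ell(\pi)}g_\pi\Big/\sum_\pi q^{2\ell(\pi)}$$
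is an idempotent with $g_ip_m=p_mg_i=qp_m$. Every $p\in H_m$ with $g_ip=qp$ for
all $i$ is a multiple of $p_m$. We have $p_0=p_1=1$.

We use the following standard facts on the Reshetikhin--Turaev functor of
$U_q(\mathfrak{gl}_N)$ \cite{RT,LZ}. An upward strand carries the module $U=R^N$
and a downward strand carries $U^*$. A positive crossing acts by
\begin{equation}\label{eq:R}
g(v_i\otimes v_j)=\begin{cases}
q\,v_i\otimes v_i&(i=j),\\
v_j\otimes v_i+h\,v_i\otimes v_j&(i<j),\\
v_j\otimes v_i&(i>j).\end{cases}
\end{equation}
A cup or a cap has $N$ non-zero entries, each of the form $q^k$ with $|k|<N$. The
relations of $\mathcal C_N$ hold. We write $J_N$ for the resulting invariant of
framed oriented links in $S^3$. The irreducible module $U_\lambda$ has the Schur
function $s_\lambda(x_1,\dots,x_N)$ as its character. The image of $p_m$ is the
symmetric power $U_m$, whose character $s_m$ is the sum of all monomials of
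degree $m$. The invariant of a knot diagram $D$ colored by $U_\lambda$ is written
$J_N(D;\lambda)$.

Cut a diagram $Q$ in $\Omega$ along a horizontal arc. The resulting tangle acts
on a module $\bigoplus M_\lambda\otimes U_\lambda$ by an operator
$T=\bigoplus T_\lambda\otimes1$. Let $\mathbf x$ act on $U$ by the diagonal matrix
with entries $x_1,\dots,x_N$, and on $U^*$ by its inverse. Put
$$\chi_N(Q)=\tr(\mathbf xT)=\sum_\lambda\tr(T_\lambda)\,s_\lambda .$$
This defines an algebra homomorphism from $\mathcal C_N$ to the ring $\Lambda_N$
of symmetric Laurent polynomials over $R$. If $\Omega$ is laid along a classical
knot diagram $D$, then $Q$ becomes a link with
\begin{equation}\label{eq:sat}
J_N=\sum_\lambda\tr(T_\lambda)\,J_N(D;\lambda).
\end{equation}

\begin{lem}\label{lem:chi}
\begin{enumerate}
\item $\displaystyle 1+h\sum_{m\ge1}\chi_N(B_{\pm m})t^m=
\prod_{i=1}^N\frac{1-q^{-1}x_i^{\pm1}t}{1-qx_i^{\pm1}t}$.
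\item The homomorphism $\chi_N\colon\mathcal C_N\to\Lambda_N$ is onto.
\item $\chi_1(Q)=q^{\wri Q}x_1^{\wind Q}$.
\item $\chi_2(Q)(x,x^{-1})=(-1)^{\rot Q}A^{\wri Q}\br Q_\Omega$, where
$z=x+x^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In a term of the trace for $B_m$, the collection of indices in the first $k$
positions can change only at $\sigma_k$. Since the braid closes up, it does not
change there. So each position keeps its index, and by \eqref{eq:R} the indices
weakly increase from left to right. Two neighbors contribute $q$ if they are equal
and $h$ otherwise. Thus the series is $\prod_i(1+hx_it/(1-qx_it))$. The operator
of $B_{-m}$ is the dual one, so there $x_i$ is replaced by $x_i^{-1}$.

(2) The logarithm of the series in (1) is
$\sum_k(q^k-q^{-k})(\sum_ix_i^{\pm k})t^k/k$, and these power sums generate
$\Lambda_N$.

In (3) and (4) the right side is multiplicative and satisfies the relations of
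$\mathcal C_1$, respectively $\mathcal C_2$. So it suffices to take $Q=B_{\pm m}$,
and then (3) follows from (1). In (4) the crossing $g_i$ is replaced by $q+e_i$,
where $e_i$ is the Temperley--Lieb generator. A maximal run of $j$ positions
joined by $e_i$'s closes to one loop, which is essential exactly when $j$ is odd.
The generating series of such runs is $b=(zt+\delta t^2)/(1-t^2)$. Hence the
series formed from the right side of (4) is
$$1+\frac{hb}{1-qb}=\frac{1-q^{-1}zt+q^{-2}t^2}{1-qzt+q^2t^2},$$
which agrees with (1).
\end{proof}

\subsection*{Decorations}
Let $L$ be a framed oriented link in an oriented $3$-manifold. A
\emph{decoration} of $L$ is a ribbon graph $\Gamma$ of the following kind.
\begin{itemize}
\item Finitely many rectangles, called \emph{boxes}, are placed on $L$, at least
one on each component. The link runs through each box from bottom to top. The
arcs of $L$ between boxes are the \emph{thick edges}.
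\item Finitely many disjoint framed oriented arcs and circles, called \emph{thin
edges}, are added in the complement. Each arc runs from the top of a box to the
bottom of a box.
\item A thin edge has multiplicity $1$. A thick edge has multiplicity $n-k$,
where $n$ is a variable and $k\ge0$ is an integer depending on the edge. At each
box the total multiplicities at the top and at the bottom agree.
\end{itemize}
For large $n$, replace each edge by as many parallel strands as its multiplicity,
and put a symmetrizer in each box. The result is a linear combination $\Gamma_n$
of framed oriented links. A sequence
$$u_n=\sum_j r_{j,n}\Gamma^j_n$$
is \emph{admissible over $L$} if the sum is finite, the $\Gamma^j$ are
decorations of $L$ which do not depend on $n$, and each sequence $r_{j,n}$ is
tame.

\section{Ghost coloring}\label{sec:ghost}

Let $Q$ be an oriented diagram in $\Omega$, cut into edges at all its crossings. A
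\emph{ghost coloring} makes each edge \emph{solid} ($\so$) or \emph{ghost}
($\gh$), so that at each crossing one of the following holds.
\begin{itemize}
\item[(a)] Each of the two strands keeps its color.
\item[(b)] The under-strand changes from ghost to solid, and the over-strand
changes from solid to ghost.
\end{itemize}
A crossing of type (b) is called a \emph{turn}. When it is drawn upward, its two
ghost edges are on the right if it is positive, and on the left if it is
negative. Smooth all turns according to the orientation. This gives a solid
diagram $Q_\so$ and a ghost diagram $Q_\gh$; crossings between the two are
forgotten. For $N\ge2$ define
$$\Delta(Q)=\sum\Big(\prod_{\text{turns}}\varepsilon h\Big)\,
q^{-\rot Q_\so}\,(-q^{-N})^{\rot Q_\gh}\,(-q^{-1})^{\wri Q_\gh}\,
y^{\wind Q_\gh}\;Q_\so\ \in\ \mathcal C_N[y^{\pm1}].$$
The sum is over all ghost colorings, and $\varepsilon$ is the sign of the
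crossing.

This is a special case of Jaeger's composition product \cite{Ja}, which Turaev
extended to surfaces \cite{Tu2}; see \cite{GG} for the framed version. We verify
the case we need, so as to fix the conventions.

\begin{lem}\label{lem:Delta}
$\Delta$ induces an algebra homomorphism
$\mathcal C_{N-1}\to\mathcal C_N[y^{\pm1}]$.
\end{lem}

\begin{proof}
Multiplicativity is clear. We check each relation locally, with the colors of the
end points fixed.

An upward braid gives a matrix indexed by words in $\so$ and $\gh$, with entries
in the Hecke algebra of the solid strands. A positive crossing gives
\begin{equation}\label{eq:G}
G\colon\quad \so\so\mapsto g\,\so\so,\qquad \gh\gh\mapsto-q^{-1}\gh\gh,\qquad
\gh\so\mapsto\so\gh,\qquad \so\gh\mapsto\gh\so+h\,\so\gh,
\end{equation}
and a negative crossing gives $G-h$. This is the skein relation. Since
$G^2=1+hG$, it also gives the second move for parallel strands.

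Consider the braid relation $G_1G_2G_1=G_2G_1G_2$. It is clear on $\so\so\so$ and
$\gh\gh\gh$. Let $\omega_i$ be the word whose only ghost is in position $i$. Both
sides act by
$$\omega_1\mapsto g\omega_3,\qquad \omega_2\mapsto g(\omega_2+h\omega_3),\qquad
\omega_3\mapsto g(\omega_1+h\omega_2+hg\omega_3).$$
The same formulas hold, with $-q^{-1}$ in place of $g$, when $\omega_i$ is the
word whose only solid letter is in position $4-i$.

Next let one strand pass over an oppositely oriented strand at the two corners of
a bigon. Let $\varepsilon$ be the sign of the first crossing met by the
over-strand. The colorings without turns give the value of the two separated
strands. A turn at the first crossing makes both edges of the bigon ghost, and a
turn at the second makes both solid. So there are exactly two other colorings, and
they have the same colors at the end points. After smoothing they give the same
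pair of arcs, except for one curl formed by the bigon. In the first it is a ghost
curl of sign $-\varepsilon$, and in the second a solid curl of sign
$\varepsilon$. The bigon is on the ghost side of a turn at the first crossing, so
its rotation number is $-\varepsilon$. The two terms therefore add up to a
multiple of
$$\varepsilon h\,(-q^{-N})^{-\varepsilon}(-q^{-1})^{-\varepsilon}
-\varepsilon h\,q^{\varepsilon}q^{N\varepsilon}=0.$$
All oriented third moves follow from the braid relation and the second moves.

A trivial circle of rotation number $\pm1$ gives $q^{\mp1}[N]-q^{\mp N}=[N-1]$.
A positive curl on the right of an upward strand gives $q\cdot q^N-hq^N$ if the
strand is solid, and $(-q^N)(-q^{-1})$ if it is ghost. A positive curl on the left
gives $q^{-1}q^N$ and $(-q^{-N})(-q^{-1})+hq^{-1}[N]$, respectively. All four
values equal $q^{N-1}$.
\end{proof}

\begin{lem}\label{lem:cancel}
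For every $Q\in\mathcal C_{N-1}$ we have
$\chi_{N-1}(Q)=\chi_N(\Delta Q)|_{y=-x_N}$.
\end{lem}

\begin{proof}
Both sides are algebra homomorphisms, so we may take $Q=B_{\pm m}$. As in the
proof of Lemma~\ref{lem:chi}(1), each position of $B_m$ keeps its color. By
\eqref{eq:G} the colorings are the words $\so^k\gh^{m-k}$, $0\le k\le m$. Hence
$\Delta$ multiplies the series $1+h\sum B_mt^m$ by
$$1+h\sum_{j\ge1}(-q^{-1})^{j-1}y^jt^j=\frac{1+qyt}{1+q^{-1}yt}.$$
At $y=-x_N$ this cancels the factor $i=N$ in Lemma~\ref{lem:chi}(1). For $B_{-m}$,
replace $y$ and the $x_i$ by their inverses.
\end{proof}

The number of ghost colorings of an $n$-parallel grows rapidly with $n$. The next
lemma says that at most one ghost can pass through a symmetrizer.

\begin{lem}\label{lem:box}
Let $P$ be the matrix of $p_m$ under \eqref{eq:G}. Its entry between the two
all-solid words is $p_m$. Its entry between words with one ghost, in positions $i$
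and $j$, is $q^{i+j-2}\nu_m\,p_{m-1}$, where $\nu_m\in R$ is tame. All other
entries are zero.
\end{lem}

\begin{proof}
The matrices $G_k$ preserve the number of ghosts, and the all-solid entry is
clear. We have $G_kP=qP$. By \eqref{eq:G}, a row of $P$ is therefore multiplied
by $q$ when $\gh\so$ is changed to $\so\gh$ in its word. A row whose word contains
$\gh\gh$ is zero, since $-q^{-1}\ne q$. Hence every row with two or more ghosts is
zero. The same holds for columns, because $PG_k=qP$.

In particular the entries with one ghost are $P_{ij}=q^{i+j-2}P_{11}$. The
relations $G_kP=qP$ for $k\ge2$ show that $P_{11}=\nu_mp_{m-1}$ for some
$\nu_m\in R$. Finally $P^2=P$ gives $\nu_m=\nu_m^2(1+q^2+\dots+q^{2m-2})$, and
both solutions of this equation have degrees $O(m)$.
\end{proof}

\begin{lem}\label{lem:finite}
Let $\Gamma$ be a decoration of a framed oriented link $L$ in $\Omega\times I$.
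There are finitely many decorations $\Gamma^j$ of $L$, integers $k_j$ and tame
sequences $r_{j,n}$ such that, for all large $n$,
$$\Delta(\Gamma_n)=\sum_jr_{j,n}\,y^{k_j}\,\Gamma^j_n .$$
\end{lem}

\begin{proof}
Draw $\Gamma$ in $\Omega$ with the blackboard framing. Insert a box at each of
the four ends of every crossing, and a box on every thin circle. This does not
change the class of $\Gamma_n$. Indeed, a new box on a thin edge contains $p_1=1$,
and a new symmetrizer on a thick edge slides along it and is absorbed by an old
one.

In $\Delta(\Gamma_n)$, first sum over the colorings inside the boxes. By
Lemma~\ref{lem:box}, we need only consider colorings of the rest in which at most
one ghost enters, and at most one leaves, each box. Define the \emph{type} of such
a coloring to be the list of the numbers of ghosts at all ends of edges. These
numbers are $0$ or $1$, so the set of possible types is finite and independent of
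$n$. Fix a type.

Consider a crossing of $\Gamma$, where a cable of $a$ strands passes over a cable
of $b$ strands. Each turn moves one ghost from the under-cable to the over-cable,
and no ghost moves in the other direction. So the number of turns is $0$ or $1$,
and it is determined by the type. If it is $0$, the solid part is the same crossing
with at most one strand removed from each cable.

Suppose that there is one turn. Then exactly one ghost is present; it enters in
the under-cable and leaves in the over-cable. Assume that the crossing is positive
and drawn upward, and number the strands of each cable from the left. Let the turn
be between the $i$th over-strand and the $l$th under-strand. The solid part
consists of $a-1$ strands crossing over $b-1$ strands, and one more strand. That
strand crosses the first $l-1$ under-strands and the first $i-1$ over-strands, once
each. This is a positive permutation braid, so it is determined by its
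permutation. Hence it equals the following product, read from the bottom:
\begin{itemize}
\item $i-1$ crossings in the incoming over-cable, which move the extra strand to
the far left;
\item the crossing of $a-1$ strands over $b-1$ strands, with the extra strand
passing freely on its left;
\item $l-1$ crossings in the outgoing under-cable.
\end{itemize}
The adjacent boxes absorb the first and third factors, which gives the scalar
$q^{i+l-2}$. The middle factor does not depend on $i$ and $l$. We regard the
extra strand in it as a new thin edge. A negative crossing is the mirror image of
this picture.

Consequently every coloring of the given type contributes a multiple of the same
$\Gamma^j_n$. Here $\Gamma^j$ is obtained from $\Gamma$ by lowering some
multiplicities by one and adding a thin edge at each crossing with a turn. After
erasing thin edges of multiplicity zero and the boxes which are not on $L$, it is a
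decoration of the same framed link $L$.

It remains to look at the coefficient. The numbers $k_j=\wind Q_\gh$ and
$\rot Q_\gh$ depend only on the type, and $\rot Q_\so=O(n)$. Outside the boxes
there is at most one turn or one crossing of two ghosts for each crossing of
$\Gamma$. The remaining factors are the scalars $q^{\pm(i+l-2)}$ and those of
Lemma~\ref{lem:box}, and their number is bounded. So the degrees of all
contributions are bounded by one linear function of $n$, and their sum is tame.
\end{proof}

\begin{prop}\label{prop:key}
Let $L$ be a framed oriented link in $\Omega\times I$, and let $1\le M\le N$.
Suppose that $u_n$ is admissible over $L$ and
$$\chi_M(u_n)=a_n\,s_{m_n}(x_1,\dots,x_M)$$
for some $a_n\in R$ and integers $m_n\ge0$. Then there is a sequence $u'_n$,
admissible over $L$, with
$$\chi_N(u'_n)=a_n\,s_{m_n}(x_1,\dots,x_N).$$
\end{prop}

\begin{proof}
Apply Lemmas~\ref{lem:cancel} and~\ref{lem:finite} $N-M$ times. We get a finite
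sum
\begin{equation}\label{eq:expand}
a_n\,s_{m_n}(x_1,\dots,x_M)=\sum_jr_{j,n}\,x^{\alpha_j}\,\chi_N(\Gamma^j_n),
\end{equation}
where the $r_{j,n}$ are tame, and the decorations $\Gamma^j$ and the Laurent
monomials $x^{\alpha_j}$ do not depend on $n$. Let $\operatorname{Alt}$ be
antisymmetrization in $x_1,\dots,x_N$, and define
$$W(f)=\frac{\operatorname{Alt}(f\,x_1^{N-1}x_2^{N-2}\cdots x_{N-1})}
{\operatorname{Alt}(x_1^{N-1}x_2^{N-2}\cdots x_{N-1})}.$$
This is a $\Lambda_N$-linear map from Laurent polynomials to $\Lambda_N$. The
bialternant formula for Schur functions says that
$W(x_1^m)=s_m(x_1,\dots,x_N)$. Antisymmetrizing first in $x_1,\dots,x_M$ and using
the same formula in $M$ variables, we see that
$W(s_m(x_1,\dots,x_M))=W(x_1^m)$.

By Lemma~\ref{lem:chi}(2), $W(x^{\alpha_j})=\chi_N(Z_j)$ for a linear combination
$Z_j$ of diagrams, independent of $n$. Put these diagrams in a collar of one
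boundary circle of $\Omega$, and regard their components as thin circles. Then
$u'_n=\sum_jr_{j,n}Z_j\Gamma^j_n$ is admissible over $L$. Applying $W$ to
\eqref{eq:expand} gives the required value of $\chi_N(u'_n)$.
\end{proof}

\begin{rem}
The ghost is the odd basis vector of the standard representation of
$\mathfrak{gl}(N|1)$, and Lemma~\ref{lem:cancel} is the familiar cancellation
property of supersymmetric polynomials. For the closure of $p_n$ and $N=2$ it
reads $x_1^n=s_n(x_1,x_2)-x_2s_{n-1}(x_1,x_2)$. The idea that a finite fermionic
sum should undo the state sum of the pattern was suggested by the quantum
determinant formula of Huynh and L\^e \cite{HL}.
\end{rem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We begin with a construction which applies to any knot diagram $D$. Let $L$ be a
satellite with winding number $w$, and let $E$ be a diagram of $L$. We may assume
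that $w\ge1$. Reversing $K$ does not change $c_\pm(D)$, so we may also assume that
$L$ is homologous to $wK$ in $V$.

Give $L$ the blackboard framing of $E$. Identify $V$ with $\Omega\times I$ by the
blackboard framing of $D$, and let $Q$ be a diagram in $\Omega$ of the framed link
$L$. Since the writhe is an invariant of framed oriented links,
\begin{equation}\label{eq:tau}
\tau:=\wri Q=\wri E-w^2\wri D .
\end{equation}
Let $\Gamma$ be the decoration with one box on each component of $L$, no thin
edges, and all multiplicities $n$. By Lemma~\ref{lem:chi}(3), symmetrizers do not
affect $\chi_1$, and $\chi_1(\Gamma_n)=q^{\tau n^2}x_1^{wn}$. By
Proposition~\ref{prop:key} there is a sequence $u_n$ in $V$, admissible over $L$,
such that
\begin{equation}\label{eq:u}
\chi_2(u_n)=q^{\tau n^2}s_{wn}(x_1,x_2).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The substitution $g_i\mapsto q+e_i$ takes $p_m$ to the Jones--Wenzl idempotent
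$f_m$. This is the unique element of the Temperley--Lieb algebra which is killed
on both sides by all $e_i$ and in which the identity has coefficient $1$. For a
decoration $\Gamma$, we write $\br{\Gamma_n}$ or $\br{\Gamma_n}_\Omega$ for the
bracket computed with Jones--Wenzl idempotents in the boxes.

If $\Gamma$ is a decoration of $L$ drawn in $\Omega$, then the crossings of
$\Gamma_n$ outside the boxes have total sign $\tau n^2+O(n)$. So
Lemma~\ref{lem:chi}(4) gives
$$\chi_2(\Gamma_n)(x,x^{-1})=\pm A^{\tau n^2+O(n)}\br{\Gamma_n}_\Omega .$$
Thus \eqref{eq:u} yields finitely many decorations $\Gamma^j$ and tame sequences
$r_{j,n}$ with
$\sum_jr_{j,n}\br{\Gamma^j_n}_\Omega=A^{\tau n^2}\varphi_{wn}(z)$. For a link in
$V$, the bracket in $\Sigma\times I$ is obtained from the bracket in $\Omega$ by
replacing $z^k$ with $\br{D^k}$. Hence
\begin{equation}\label{eq:identity}
\sum_jr_{j,n}\br{\Gamma^j_n}=A^{\tau n^2}\br{D;wn}.
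\end{equation}
We estimate the left side by means of the diagram $E$.

\begin{clm}\label{clm:JW}
In the basis of crossingless diagrams, every coefficient of $f_m$ has
$\maxd\le0$ and $\mind\ge0$.
\end{clm}

\begin{proof}
Multiplying a basis diagram by $e_i$ creates at most one loop. So multiplication
by $q+e_i$ raises the maximal degree of the coefficients by at most $2$, and the
coefficients of the image of $q^{\ell(\pi)}g_\pi$ have $\maxd\le4\ell(\pi)$. The
denominator of $p_m$ has maximal degree $4\max_\pi\ell(\pi)$. This proves the
first inequality. By uniqueness $f_m$ is invariant under $A\mapsto A^{-1}$, which
gives the second.
\end{proof}

\begin{clm}\label{clm:upper}
For every decoration $\Gamma$ of $L$ in $\Sigma\times I$,
$$\maxd\br{\Gamma_n}\le c(E)n^2+O(n),\qquad
\mind\br{\Gamma_n}\ge-c(E)n^2-O(n).$$
\end{clm}

\begin{proof}
Take an ambient isotopy which carries the framed link $L$ to the position given by
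$E$, and let it carry $\Gamma$ along. Make the boxes small and move them away from
the crossings. Put the thin edges in general position, and represent their
framings by curls. We obtain a diagram of $\Gamma$, independent of $n$, in which
the crossings of two thick edges are exactly the crossings of $E$.

Expand each Jones--Wenzl idempotent. By Claim~\ref{clm:JW} it is enough to prove
the estimates for each resulting link diagram. Such a diagram has at most
$c(E)n^2+O(n)$ crossings. Surround each box and each crossing of $\Gamma$ by a
small disk. The link diagram meets the boundaries of these disks in $O(n)$ points.
In the all-A state a crossing of two cables becomes a family of monotone
staircases, so no loop lies inside a disk. Hence the all-A state has $O(n)$ loops,
and the same is true of the all-B state. The constants depend only on the diagram
of $\Gamma$. Now apply \eqref{eq:span}.
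\end{proof}

Compare the degrees of the two sides of \eqref{eq:identity}, using
Claim~\ref{clm:upper} and Lemma~\ref{lem:adeq}. Dividing by $n^2$ and letting
$n\to\infty$, we get
$$\tau+w^2c(D)\le c(E),\qquad \tau-w^2c(D)\ge-c(E).$$
By \eqref{eq:tau} these say that $c(E)\mp\wri E\ge w^2(c(D)\mp\wri D)$, that is,
$c_\mp(E)\ge w^2c_\mp(D)$.
\end{proof}

\section{Fully twisted closed braids}\label{sec:braid}

The colored brackets of most torus knots have too small a span to give the
crossing number. We use $J_N$ for larger $N$ instead.

For a partition $\mu$ put
$$\kappa(\mu)=\sum_i\mu_i(\mu_i+1-2i),\qquad \rho(\mu)=\sum_i\mu_i(N+1-2i).$$
The full twist of $k$ strands acts on the summands $U_\mu$ of $U^{\otimes k}$ by
$q^{\kappa(\mu)}$. The quantum dimension $d_\mu$ of $U_\mu$ has extreme terms
$q^{\pm\rho(\mu)}$. If $U_m^{\otimes b}=\bigoplus M_\mu\otimes U_\mu$ and the
closure of a braid $\alpha$ on $b$ strands is a knot diagram $D$, then
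\begin{equation}\label{eq:trace}
J_N(D;m)=\sum_\mu\tr(\alpha|M_\mu)\,d_\mu .
\end{equation}
See \cite{LZ} for these facts.

To estimate degrees we specialize $A$ to a positive transcendental number, and use
the inner products in which the standard bases are orthonormal. By \eqref{eq:R},
$g$ is symmetric with eigenvalues $q$ and $-q^{-1}$. So transposition reverses
braid words, and $p_m$ is an orthogonal projection. Let
$X\colon U_k\otimes U_l\to U_l\otimes U_k$ be the positive crossing of two cables.
Then $X^{\mathsf T}X$ is the full twist of all $k+l$ strands, divided by the full
twists of the two cables. The summands of $U_k\otimes U_l$ are the $U_{(k+l-j,j)}$
with $0\le j\le\min(k,l)$. On such a summand $X^{\mathsf T}X$ acts by the square of
\begin{equation}\label{eq:sing}
q^{(k-j)(l-j)-j}.
\end{equation}
These numbers are therefore the singular values of $X$. For $k,l\le n$ the
exponents lie between $-n$ and $n^2$.

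For links without decorations, a bound like the following is due to van der Veen
\cite{vdV}.

\begin{lem}\label{lem:upperN}
Let $L$ be a link in $S^3$ with the blackboard framing of a diagram $E$. For every
decoration $\Gamma$ of $L$,
$$\maxd J_N(\Gamma_n)\le2c_+(E)n^2+O(n),\qquad
\mind J_N(\Gamma_n)\ge-2c_-(E)n^2-O(n).$$
\end{lem}

\begin{proof}
Draw $\Gamma$ in the plane as in Claim~\ref{clm:upper}, with all boxes and
crossings pointing upward. Insert symmetrizers at the four ends of each crossing of
$E$. Then $J_N(\Gamma_n)$ is a composition of the following operators, each
tensored with identities: symmetrizers, one operator $X^{\pm1}$ for each crossing
of $E$, and $O(n)$ single crossings, cups and caps. Each operator of the last kind
has norm at most $N\max(q,q^{-1})^N$. By \eqref{eq:sing} there is a constant $C$,
independent of $n$ and $q$, such that
$$|J_N(\Gamma_n)|\le\begin{cases}(Nq)^{Cn}\,q^{c_+(E)n^2}&(q>1),\\
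(N/q)^{Cn}\,q^{-c_-(E)n^2}&(q<1).\end{cases}$$
Fix $n$, and let $q=A^2$ tend to $\infty$ or to $0$.
\end{proof}

\begin{lem}\label{lem:twist}
Let the knot diagram $D$ be a connected sum of fully twisted closed braids, each on
at most $N$ strands. Then
$$\maxd J_N(D;m)=2c_+(D)m^2+O(m),\qquad \mind J_N(D;m)=-2c_-(D)m^2+O(m).$$
\end{lem}

\begin{proof}
The quotient $J_N(D;m)/d_m$ is multiplicative under connected sum, and taking the
mirror image replaces $A$ by $A^{-1}$. So let $D$ be the closure of
$\alpha=(\sigma_1\cdots\sigma_{b-1})^b\beta$, where $\beta$ is a positive word of
length $\ell$ and $b\le N$. In this proof we measure degrees in $q$.

The sum \eqref{eq:trace} is over partitions $\mu$ of $bm$ with at most $b$ parts.
Identify $M_\mu$ with the space of highest weight vectors of weight $\mu$ in
$U_m^{\otimes b}$. By \eqref{eq:sing} and the argument of Lemma~\ref{lem:upperN},
the trace on $M_\mu$ of a positive word of length $k$ has degrees between $-km$ and
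$km^2$. For $\mu=(bm)$ the space $M_\mu$ is a line, on which every $\sigma_i$ acts
by $q^{m^2}$. For $\mu=(m,\dots,m)$ it is again a line. On this line every
$\sigma_i$ acts by $\pm q^{-m}$, because $(2m-j,j)$ is contained in $\mu$ only for
$j=m$.

The term of $\mu$ in \eqref{eq:trace} thus has maximal degree at most
$c(D)m^2+\rho(\mu)$, with equality for $\mu=(bm)$. This partition is the only one
which maximizes $\rho$. So the maximal degree of the sum is $c(D)m^2+O(m)$.

The full twist in $\alpha$ acts on $M_\mu$ by $q^{\kappa(\mu)-bm(m-1)}$. Hence the
term of $\mu$ has minimal degree at least
$$\kappa(\mu)-bm(m-1)-\ell m-\rho(\mu)=\sum_i\mu_i^2-bm^2-(Nb-b+\ell)m,$$
with equality for $\mu=(m,\dots,m)$. This partition is the only one which minimizes
$\sum\mu_i^2$. So the minimal degree of the sum is $-(Nb-b+\ell)m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Put $D'=D_1\#\cdots\#D_r$, and choose $N\ge2$ as in Lemma~\ref{lem:twist}. Let
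$\tau$ and $u_n$ be as in \eqref{eq:tau} and \eqref{eq:u}. We may assume that $V$
lies in a solid torus $V'=\Omega\times I$ laid along $D'$, in which $K$ is drawn as
the core with $D_0$ tied into it.

The diagram of $u_n$ in $V'$ is obtained from its diagram in $V$ by cutting along a
horizontal arc and inserting a parallel of the long knot $D_0$. For
$U_q(\mathfrak{gl}_2)$ this parallel acts on every summand $U_\lambda$ by the
scalar $\theta_\lambda=J_2(D_0;\lambda)/d_\lambda$. So the coefficient of
$s_\lambda$ in $\chi_2$ is multiplied by $\theta_\lambda$, and in $V'$ we have
$$\chi_2(u_n)=q^{\tau n^2}\theta_{wn}\,s_{wn}(x_1,x_2).$$
Apply Proposition~\ref{prop:key} in $V'$ with $M=2$, and then \eqref{eq:sat}. We
obtain a sequence $u'_n$, admissible over $L$, with
$$J_N(u'_n)=q^{\tau n^2}\,\theta_{wn}\,J_N(D';wn).$$
Now $\theta_m=\pm A^{m^2\wri D_0}\br{D_0;m}/[m+1]$. By Lemma~\ref{lem:adeq} its
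maximal degree is $2c_+(D_0)m^2+O(m)$ and its minimal degree is
$-2c_-(D_0)m^2+O(m)$. Lemmas~\ref{lem:upperN} and~\ref{lem:twist} therefore give
$$\tau+w^2c_+(D)\le c_+(E),\qquad \tau-w^2c_-(D)\ge-c_-(E).$$
By \eqref{eq:tau}, the first inequality is $c_-(E)\ge w^2c_-(D)$ and the second is
$c_+(E)\ge w^2c_+(D)$. Taking $L=K$ gives $c(K)=c(D)$.
\end{proof}

\section{Remarks on virtual knots and wrapping numbers}\label{sec:rem}

A virtual knot is a knot in a thickened surface, up to homeomorphisms of the
surface and addition or removal of handles away from a diagram. Its diagrams lie
on surfaces of varying genus, whereas in Theorem~\ref{thm:main} the surface is
fixed. The inequality remains true when the surface is allowed to change.

\begin{thm}\label{thm:virtual}
Let $D$ be a proper alternating virtual knot diagram in the sense of \cite{Kam},
realized on a surface $\Sigma$ whose genus is the supporting genus of $D$. Let
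$K\subset\Sigma\times I$ be the knot it represents, and let the knot $L$ be a
satellite of $K$ with winding number $w$. Then every virtual diagram of $L$ has at
least $w^2c(D)$ real crossings.
\end{thm}

\begin{proof}
We use three known results.
\begin{itemize}
\item[(i)] A realization of a virtual knot has minimal genus if and only if the knot
meets every annulus isotopic to $\gamma\times I$, for every essential simple closed
curve $\gamma$. Such a realization is unique up to isotopy and homeomorphism of the
surface \cite{Ku}.
\item[(ii)] A virtual knot diagram with the least number of real crossings has
minimal supporting genus \cite{Ma,BR}.
\item[(iii)] The diagram $D$ has the least number of real crossings among the
virtual diagrams of $K$ \cite{BK,BKS}.
\end{itemize}
Assume $w\ne0$. It suffices to show that $(\Sigma,L)$ has minimal genus. For then,
by (i) and (ii), a minimal virtual diagram of $L$ is realized by a diagram of $L$ on
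$\Sigma$, and Theorem~\ref{thm:main} applies.

We may assume that $\Sigma\ne S^2$. By (ii) and (iii), $(\Sigma,K)$ has minimal
genus, so $K$ does not lie in a ball. Hence $\partial V$ is incompressible outside
$V$. It is also incompressible in $V\setminus L$, since $w\ne0$. Suppose that $L$
misses an annulus $F$ as in (i). Choose $F$ transverse to $\partial V$ with the least
number of intersection circles. Since $\Sigma\times I$ is irreducible, the innermost
disk argument shows that every circle is essential in $F$, and hence homotopically
non-trivial in $\Sigma\times I$. So $F\cap V$ is a union of disjoint incompressible
annuli in a solid torus. Such annuli are boundary parallel, and their union misses a
core of $V$. Thus $K$ can be isotoped off $F$, contrary to (i).
\end{proof}

\begin{rem}
Adequacy was used in Section~\ref{sec:proof} only through Lemma~\ref{lem:adeq}.
Moreover, multiplying \eqref{eq:expand} by a fixed power $x_1^k$ before applying
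$W$ replaces $wn$ by $wn+k$ in \eqref{eq:identity}. So for an \emph{arbitrary} knot
$K$ with diagram $D$, every satellite of winding number $w$ satisfies
$$c(L)\ge w^2\limsup_{m\to\infty}
\frac{\maxd\br{D;m}-\mind\br{D;m}}{2m^2}.$$
For $L=K$ this is the usual bound by the span of the colored Jones polynomial; see
\cite{KL}.
\end{rem}

The \emph{wrapping number} $\eta$ of $L$ is the least number of points in which $L$
meets a meridian disk of $V$. The strongest form of the satellite conjecture is
$c(L)\ge\eta^2c(K)$; see \cite{BM,Ke}. For the companions considered here, our
theorems prove it whenever $\eta=w$, for instance for all closed braid patterns. The
following problems remain open.

\begin{qst}
Let $K$ be an alternating knot.
\begin{itemize}
\item[(1)] Does $c(L)\ge\eta^2c(K)$ hold when $\eta>w$?
\item[(2)] Let $L_1$ and $L_2$ be disjoint satellites of $K$ with winding numbers
$w_1$ and $w_2$. Must $L_1$ pass over $L_2$ at least $w_1w_2c(K)$ times in every
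diagram of $L_1\cup L_2$?
\end{itemize}
\end{qst}

Our argument starts from $\chi_1$, which sees only the homology class and the writhe
of the pattern, so it does not reach (1). Question (2) concerns the original,
two-curve definition of the asymptotic crossing number in \cite{FH}. It is not
settled by Corollary~\ref{cor:asym}, in which self-crossings are counted.

\end{document}
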